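\documentclass[a4paper,12pt]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amsthm,amssymb,enumerate}
\usepackage[colorlinks=true]{hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\capa}{cap}
\newcommand{\R}{\mathcal R}
\newcommand{\eps}{\varepsilon}
\newcommand{\len}[1]{\|#1\|}

\title{The Burning Number Conjecture Holds for Large Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
According to the Burning Number Conjecture, every connected graph on $n$ vertices can be burned in $\lceil\sqrt n\rceil$ rounds. We prove this for all sufficiently large $n$. The best general bound so far was $(1+o(1))\sqrt n$, due to Norin and Turcotte. We show that a tree with $O(\sqrt n)$ leaves that comes close to the conjectured bound consists mostly of a few long paths, or mostly of about $\sqrt n$ legs of length about $\sqrt n$. We then burn trees of both kinds within the exact bound.
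\end{abstract}

\section{Introduction}

Graph burning was proposed by Bonato, Janssen and Roshanbin~\cite{BJR} to measure how quickly information can spread through a network. In every round, the fire passes from each burned vertex to its neighbours, and one more vertex is set on fire. A graph $G$ is \emph{$k$-burnable} if it can be burned entirely in $k$ rounds, and its \emph{burning number} $b(G)$ is the least such $k$. The path on $n$ vertices has burning number $\lceil\sqrt n\rceil$, and it was conjectured in~\cite{BJR} that no connected graph is slower to burn.

\medskip
\noindent\textbf{Burning Number Conjecture (BNC).} Every connected graph $G$ on $n$ vertices satisfies $b(G)\le\lceil\sqrt n\rceil$.
\medskip

Adding edges cannot increase the burning number, so only trees need to be considered. The general upper bound was lowered to $\sqrt{12n/7}+3$ by Bessy et al.~\cite{Bessy}, to $\sqrt{3n/2}+O(1)$ by Land and Lu~\cite{LL}, and to $\lceil\sqrt{4n/3}\rceil+1$ by Bastide et al.~\cite{Bastide}. Norin and Turcotte~\cite{NT} then obtained
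$$b(G)\le(1+o(1))\sqrt n,$$
which is the best bound known to us for large $n$. They used random covers of metric trees. Wu and Lu~\cite{WL} recently removed the error from this continuous statement, and left the passage to the discrete problem open. Our main result removes the error from the bound itself.

\begin{theorem}\label{th:main}
There is an integer $n_0$ such that every connected graph $G$ on $n\ge n_0$ vertices satisfies $b(G)\le\lceil\sqrt n\rceil$.
\end{theorem}

The exact bound was known for special classes, including spiders~\cite{BL}, caterpillars~\cite{LHH}, combs~\cite{PM}, trees with no or few vertices of degree two~\cite{Mur,NJZ}, and large graphs of minimum degree at least three~\cite{Bastide,NT}. For trees whose vertices all lie within distance $p$ of a path, Bastide et al.\ reduced the BNC to finitely many cases and proved a bound of the form $\sqrt{n+O(p^4)}$. Theorem~\ref{th:main} and the next statement give both conclusions with no dependence on $p$.

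\begin{theorem}\label{th:const}
There is a constant $c_0$ such that every connected graph $G$ on $n$ vertices satisfies $b(G)\le\lceil\sqrt{n+c_0}\rceil$.
\end{theorem}

We do not settle the BNC for $n<n_0$, and the value of $n_0$ given by the proof is very large.

Two quite different trees on $k^2$ vertices need $k$ rounds: the path, and the comb with $k$ teeth of $k$ vertices each. This suggests the following definitions, in which $k$ is understood. A tree on at most $k^2$ vertices is \emph{$\delta$-path-like} if some family of at most $\delta k$ paths covers all but at most $\delta k^2$ of its vertices. It is \emph{$\delta$-spider-like} if it has at least $(1-\delta)k$ vertices at pairwise distance at least $2(1-\delta)k$.

\begin{theorem}\label{th:stab}
For every $\delta>0$ there is $\xi>0$ such that the following holds for large $k$. If a tree $T$ has at most $k^2$ vertices and at most $3k$ leaves, and $b(T)\ge(1-\xi)k$, then $T$ is $\delta$-path-like or $\delta$-spider-like.
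\end{theorem}

A \emph{pendant subtree} is one of the two components left by deleting an edge. A tree is \emph{$k$-reduced} if it has at most $3k$ leaves, and no ball of radius $k-1$ contains three disjoint pendant subtrees with at least $5k/2$ vertices in total.

\begin{theorem}\label{th:path}
There is $\delta>0$ such that, for large $k$, every $k$-reduced $\delta$-path-like tree on at most $k^2$ vertices is $k$-burnable.
\end{theorem}

\begin{theorem}\label{th:spider}
There is $\delta>0$ such that, for large $k$, every $k$-reduced $\delta$-spider-like tree on at most $k^2$ vertices is $k$-burnable.
\end{theorem}

We work with the usual formulation in terms of balls. Write $B(v,r)$ for the set of vertices at distance at most $r$ from $v$. For a finite set $\R$ of nonnegative integers, a graph is \emph{$\R$-burnable} if it can be covered using one ball of each radius in $\R$. Being $k$-burnable is the same as being $\{0,\dots,k-1\}$-burnable~\cite{BJR}. The \emph{capacity} of $\R$ is $\capa(\R)=\sum_{r\in\R}(2r+1)$, so $\{0,\dots,k-1\}$ has capacity $k^2$.

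Section~\ref{sec:gen} derives Theorems~\ref{th:main} and~\ref{th:const} from the other three. Theorems~\ref{th:path}, \ref{th:spider} and~\ref{th:stab} are proved in Sections~\ref{sec:path}, \ref{sec:spider} and~\ref{sec:stab}, which are independent of each other. We point out borrowed ideas where they occur, but the proofs do not rely on results from the papers above. We close with some open questions.

The number of vertices of $T$ is $|T|$. A path is \emph{bare} if all its vertices have degree at most two in the tree. In a rooted tree, the \emph{subtree at $v$} consists of $v$ and its descendants, and a path is \emph{descending} if each of its vertices is the parent of the next. Constants hidden in $O(\cdot)$ are absolute.

\section{General bounds}\label{sec:gen}

\subsection{Proof of Theorems~\ref{th:main} and~\ref{th:const}}

By Theorems~\ref{th:stab}, \ref{th:path} and~\ref{th:spider}, there is $k_0$ such that for $k\ge k_0$, every $k$-reduced tree on at most $k^2$ vertices is $k$-burnable.

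If $T$ is not $k$-reduced, then there is a tree $T_1$, possibly empty, with $|T_1|\le|T|-5k/2$ and such that $b(T_1)\le k-1$ implies $b(T)\le k$. Indeed, if $T$ has more than $3k$ leaves, we delete them and increase every radius by one, as in~\cite{Bastide}. Otherwise we delete three pendant subtrees and spend the radius $k-1$ on them.

Induction on $k$ now shows that every tree $T$ with $|T|\le k^2-k_0^2$ is $k$-burnable: we have $k>k_0$, and either $T$ is $k$-reduced or $|T_1|\le(k-1)^2-k_0^2$. This gives Theorem~\ref{th:const}. Finally, let $k\ge2k_0^2$ and $|T|\le k^2$. Either $T$ is $k$-reduced, or $|T_1|\le(k-1)^2-k/2\le(k-1)^2-k_0^2$. In both cases $b(T)\le k$, which gives Theorem~\ref{th:main}.\qed

\subsection{Elementary facts}

We use the following standard observations about trees.
\begin{enumerate}[(F1)]
\item A set of diameter at most $2r$, and in particular a subtree on at most $2r+1$ vertices, lies in a ball of radius $r$. A subtree of an $\R$-burnable tree is $\R$-burnable.
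\item If $c$ is the ancestor at distance $r'$ of a deepest vertex, then $B(c,r')$ contains the subtree at $c$. Hence two balls of radii $r'$ and $r$ cover any tree on at most $(r'+1)+(2r+1)$ vertices.
\item Let $C\ge1$. A tree with edge lengths at most $1$ and total length at least $C$ is a union of edge-disjoint subtrees, called \emph{pieces}, with lengths in $[C,3C]$. If there are $q$ pieces, then there are at most $2q$ pairs $(Q,v)$ such that the piece $Q$ shares the vertex $v$ with another piece.
\end{enumerate}
For (F3), take a lowest vertex with total length at least $C$ below it. Some of the branches below it have total length in $[C,2C]$. Cut them off, repeat, and add the final remainder to the last piece. The incidence graph between pieces and shared vertices is a tree in which shared vertices have degree at least two, which gives the count.

\section{Path-like Trees}\label{sec:path}

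Suppose that $|T|\le\capa(\R)$ and that $T$ is rooted. A \emph{move} removes a set $\R'$ of radii from $\R$, and deletes from $T$ the subtree at some non-root vertex. This subtree must have at least $\capa(\R')$ vertices and be covered by balls with radii $\R'$. Moves preserve the inequality $|T|\le\capa(\R)$. We will use up the large radii by moves, and then finish with the small ones.

\subsection{Inductive Lemmas}

Let $t_0,\dots,t_\ell$ be a path going towards the root, let $T_i$ be the subtree at $t_i$, and suppose that $t_0$ is a deepest vertex of $T_\ell$. Put $h_0=0$, and let $h_i$ be the largest distance from $t_i$ to a vertex of $T_i\setminus T_{i-1}$. Note that $h_i\le i$. A radius $r<\ell/2$ is \emph{good} if, for some $j$ with $r\le j\le2r$, we have $T_j\subseteq B(t_r,r)$ and $|T_j|\ge2r+1$. It is \emph{bad} otherwise. A good radius provides a move. The following lemma adapts the counting argument behind the bound of Bastide et al.~\cite{Bastide}.

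\begin{lemma}\label{lem:bad}
If $\rho\le\ell/2$ and $h_i\le h$ for all $i$, then at most $1+\min(\rho,h)/2$ radii smaller than $\rho$ are bad.
\end{lemma}

\begin{proof}
Let $\phi(r)$ be the largest $j$ such that $i+h_i\le2r$ for all $i\le j$. Then $r\le\phi(r)\le2r$ and $T_{\phi(r)}\subseteq B(t_r,r)$. Put $\psi(r)=2r-\phi(r)-1<r$ and $\Sigma(r)=\sum_{i\le\phi(r)}h_i$. Since $|T_{\phi(r)}|\ge\phi(r)+1+\Sigma(r)$, a bad radius satisfies
$$\Sigma(r)\le\psi(r)<h_{\phi(r)+1}.$$
Let $r<r'$ be consecutive bad radii. If $\phi(r')=\phi(r)$, then $\psi(r')\ge\psi(r)+2$. Otherwise $\psi(r')\ge\Sigma(r')\ge\Sigma(r)+\psi(r)+1$, and this case occurs at most once with $\Sigma(r)=0$. So $\psi$ increases by at least two from one bad radius to the next, with at most one increase of one. Its values lie in $[0,\min(\rho,h)-1]$, and the bound follows.
\end{proof}

In particular, if $\rho$ is large and at most $\rho/5$ radii in $[0,\rho)$ are unavailable, then some available radius in $[\rho/4,\rho)$ is good.

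The next lemma is related to a theorem of Tan and Teh~\cite{TT} on forests with a fixed number of long paths. Put $\gamma=10^{-7}$.

\begin{lemma}\label{lem:absorb}
Let $\rho$ be a large even integer, and let $\R\subseteq[0,\rho)$ have at least $(1-\gamma)\rho$ elements. Let $T$ be a tree with $|T|\le\capa(\R)$ in which at most $\gamma\rho$ disjoint bare paths cover all but at most $\gamma\rho^2$ vertices. Then $T$ is $\R$-burnable.
\end{lemma}

\begin{proof}
By attaching one more bare path at a leaf, we may assume that $|T|=\capa(\R)$. Some bare path then has at least $3000\rho$ vertices. Delete its middle edge, and root the two resulting trees at the ends of that edge. We treat each of them as follows. If the subtree at some vertex is a descending path on at least $1000\rho$ vertices, we set aside a maximal such subtree. Otherwise we make a move at a deepest vertex, with a good radius in $[\rho/4,\rho)$.

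A move deletes at most $2\rho$ vertices of any bare path. After that, the rest of this path is set aside unless it has fewer than $1000\rho$ vertices. Thus moves delete at most $1002\rho$ vertices of each given bare path, and at most $1004\gamma\rho^2$ vertices in all. There are therefore at most $2008\gamma\rho$ moves, and a good radius is always available. Because of the long bare path at the root, the process ends by setting aside all that remains.

We are left with $p\le\rho/1000$ paths, each on at least $1000\rho$ vertices, and at most $\rho/1000$ radii in $[0,\rho)$ are unavailable. Lengthen one path so that the total number of vertices equals the remaining capacity. To \emph{spend} $r$ on a path is to remove $2r+1$ vertices from one of its ends. The radii $r$ and $\rho-1-r$ form a \emph{couple}, of capacity $2\rho$. A couple is \emph{intact} if both its radii are available, and an available radius is \emph{single} if its partner is not.

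First spend the single radii one at a time, always on a longest path. Their capacity is at most $\rho^2/500$, so all paths keep at least $900\rho$ vertices. Now treat the paths in turn. On each one, spend the radii that are currently single. Then, except on the last path, spend at most three radii from distinct intact couples so as to make its order a multiple of $2\rho$. To do this, use one radius if the order is odd. If the order $m$ is even and not a multiple of $2\rho$, use distinct $r,r'$ with $r+r'+1\equiv m/2\pmod\rho$. Such $r,r'$ are not partners, and they can be found in intact couples because at most $2\rho/1000+6p\le\rho/100$ radii lie outside intact couples.

Each path receives at most six radii in this last stage, so none is exhausted. At the end only intact couples are available, and their capacity equals the number of remaining vertices. Hence the order of the last path is also a multiple of $2\rho$, and the couples cover all the paths.
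\end{proof}

\subsection{Proof of Theorem~\ref{th:path}}

Let $c=\gamma/100$, let $\eps>0$ be small in terms of $c$, and put $\delta=\eps^2$ and $h=\lceil\eps k\rceil$. Choose a multiple $\rho$ of $4$ with $ck/2\le\rho\le ck$. Radii in $[0,\rho)$ are \emph{small} and radii in $[\rho,k)$ are \emph{large}. By attaching a path at a leaf, we may assume that $|T|=k^2$, with $\delta k+1$ paths covering all but $\delta k^2$ vertices.

Apply (F3) with $C=\rho^2$ to obtain $q\ge k^2/(4\rho^2)$ pieces. Call a vertex \emph{special} if it is shared or its degree is not two. At most $6k$ vertices have degree other than two, so some piece $P$ has at most $2+6k/q\le\gamma\rho/2$ special vertices. Its other vertices form at most $\gamma\rho/2$ bare paths. Root $T$ in $P$.

Let $T^\circ$ be the subtree formed by the vertices having a descendant at distance $h$. Each other vertex is less than $h$ above a leaf, so $|T\setminus T^\circ|\le3kh$. The subtrees of $T$ at the childless vertices of $T^\circ$ are disjoint and have more than $h$ vertices. Each of them contains an end of one of the given paths or avoids all these paths, so there are $O(\eps k)$ of them. A \emph{fork} is a vertex with at least two children in $T^\circ$. There are $O(\eps k)$ forks, and deleting the edges from forks to their children splits $T^\circ$ into $O(\eps k)$ descending paths, called \emph{threads}.

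We make moves as long as a large radius is available. If the current tree has a vertex at distance more than $4k$ from $P$, let $t_0$ be a vertex farthest from $P$. Otherwise let $t_0$ be a deepest vertex, and stop if its depth is at most $4k$. We use the notation of Lemma~\ref{lem:bad} with $\ell=4k$. Assume for now that at most $\gamma\rho$ small radii have been used. There are three cases.

\emph{Case 1: $h_i>h$ for some $i$.} Then $t_i$ is a fork. We make a move with a good radius $r\in[\rho/4,\rho)$. Either it deletes the fork, or it deletes $t_h,\dots,t_r$, which are at least $\rho/8$ vertices lying among the top $4k$ vertices of their threads. This case therefore occurs $O(\eps k+\eps k^2/\rho)=O(\eps k/c)$ times.

\emph{Case 2: all $h_i$ are at most $h$, and an available large radius is good.} We use that radius.

\emph{Case 3: all $h_i$ are at most $h$, and no available large radius is good.} By Lemma~\ref{lem:bad}, at most $1+h/2$ large radii remain. Let $R$ be one of them. We make a move with $R$ and one small radius, so this case occurs at most $1+h/2$ times. Write $|T_{2R+\rho}|=2R+\rho+1+W$.

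If $W\ge3h$, take an available $r\in[3\rho/4,\rho)$, and put $a=2r-h$ and $a'=a+1+2R-2h$. Then $T_a\subseteq B(t_r,r)$, and $T_{a'}\setminus T_a$ has diameter at most $2R$. Since $a'\ge2R+\rho$, we have $|T_{a'}|\ge a'+1+3h=2r+2R+2$, so we may delete $T_{a'}$.

If $W<3h$, then all but at most $3h$ integers in $[1,2R+\rho]$ are of the form $|T_i|$. Hence, for some available $r\in[\rho/4,\rho/2)$, there are $a,a'$ with $|T_a|=2r+1$ and $|T_{a'}|=2r+2R+2$. By (F1), the radii $r$ and $R$ cover the subtrees $T_a$ and $T_{a'}\setminus T_a$, and we again delete $T_{a'}$.

Altogether we use $O(\eps k/c)\le\gamma\rho$ small radii, as assumed. Let $T'$ be the final tree. If it has depth at most $4k$, then counting along the threads gives $|T'|=O(\eps k^2)\le\gamma\rho^2$, and Lemma~\ref{lem:absorb} applies with the remaining small radii. Otherwise no large radius remains, so $|T'|\le\rho^2<|P|$. Some vertex of $P$ has then been deleted, which happens only once all vertices are within distance $4k$ of $P$. Thus $T'\setminus P$ has at most $4k$ vertices on each thread, and $O(\eps k^2)\le\gamma\rho^2/2$ vertices in total. Lemma~\ref{lem:absorb} applies again, with what is left of the bare paths of $P$.\qed

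\section{Spider-like Trees}\label{sec:spider}

In a spider-like tree, almost every ball has to serve a leg of its own. The smallest balls can do so only with help from the largest ones, and the main task is to arrange this help. Fix $\eps=10^{-8}$, $\delta=\eps^5$ and $s=\lfloor\eps k\rfloor$. Let $T$ be as in Theorem~\ref{th:spider}, and let $X_0$ be a set of vertices showing that it is $\delta$-spider-like.

\subsection{Preparing the tree}

A \emph{limb} is a pendant subtree with between $k-19s$ and $k+s$ vertices. For $i=1,2,\dots$, if the current tree has two disjoint limbs inside a ball of radius $k-i$, we delete them. We stop at the first $i$ for which this fails. Let $j$ be the number of deletions, let $T'$ be the remaining tree, and put $\kappa=k-j$. It suffices to show that $T'$ is $\kappa$-burnable. We have $j\le0.6k$ and
$$|T'|\le k^2-2(k-19s)j\le\kappa^2+38sj.$$
Each deletion removes at most two vertices of $X_0$, and at most one if $i>\delta k$. So at least $(1-2\delta)k-j$ of them survive. The open balls of radius $(1-\delta)k$ around these are disjoint, and each has at least $(1-\delta)k$ vertices of $T'$. Hence $(1-3\delta)k^2-jk\le|T'|\le k^2-1.9kj$, which gives $j\le4\delta k$.

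From now on we work in $T'$, rooted at a centroid. Let $\rho=k-4s$. Cover $T'$ greedily: take a deepest uncovered vertex $x$, let $c_x$ be its ancestor at distance $\rho$ (or the root if there is none), and add the ball $B(c_x,\rho)$. The chosen vertices $x$ form a set $X$ with pairwise distances greater than $2\rho$. Each ball contains at most one vertex of $X_0$, so $N=|X|\ge(1-6\delta)k$. If the subtree at some vertex contains exactly one $x\in X$, then $x$ is a deepest vertex of this subtree. Indeed, the earlier centres lie outside it, so an earlier ball containing a deeper vertex would also contain $x$.

Call $x\in X$ \emph{thin} if $|B(x,k-9s)|<k+s$, and \emph{thick} otherwise. For thin $x$, take a path of length $k-9s$ starting at $x$. Fewer than $10s$ vertices of $B(x,k-9s)$ lie off this path. Deleting the edge that follows its first $k-19s$ edges therefore leaves $x$ in a limb contained in that ball. This limb avoids the centroid, so $x$ is a deepest vertex of it. As we could not delete two more limbs,
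\begin{equation}\label{eq:thin}
d(x,y)\ge2\kappa-1\quad\text{for all distinct thin }x,y.
\end{equation}
Let $D_x=B(x,\kappa-1)$ for thin $x$, and $D_x=B(x,k-9s)$ for thick $x$. These sets are disjoint, and each has at least $\kappa$ vertices. Put $u=\kappa-N$, the number of spare radii, and $Z=|T'|-\kappa N$. Then
\begin{equation}\label{eq:Z}
u\le6\delta k,\qquad 0\le Z\le10\delta k^2,\qquad Z\le\kappa u+38sj.
\end{equation}

Let $\mu=\lceil\sqrt\delta\,k\rceil$ and $L=\kappa-1-\mu\ge\rho$. Call $x\in X$ \emph{plain} if $|D_x|<\kappa+\mu$ and $D_x$ avoids the root. Plain vertices are thin, and at most $Z/\mu+1=O(\sqrt\delta\,k)$ vertices of $X$ are not plain. For plain $x$, let $q_x$ be its ancestor at distance $L$, let $Q_x$ be the subtree at $q_x$, and put $\sigma_x=|Q_x|-L-1$. Fewer than $\mu$ vertices of $D_x$ lie off the path from $x$ to the root. Hence $Q_x\subseteq D_x$, $\sigma_x<\mu$, and $x$ is a deepest vertex of $Q_x$. We will use the following observation.
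\begin{itemize}
\item[($*$)] Let $y$ be plain, let $t\ge0$, and let $c$ be a vertex outside $Q_y\setminus\{q_y\}$ with $d(c,y)\le r+t$. Then $Q_y\setminus B(c,r)$ lies in a subtree with at most $t+2\sigma_y$ vertices.
\end{itemize}
Indeed, only the $t$ lowest levels of $Q_y$ can be missed. They lie in the subtree formed by the last $t+\sigma_y$ vertices of the path from $q_y$ to $y$ and whatever hangs from them.

The next claim finds many triples of legs that are attached close together.

\begin{claim}\label{cl:triples}
Let $u'\ge0$ and $g\ge1$ be integers with $u'+g\le s$. Let $Y$ be a set of plain vertices with $m=N-|Y|\le10^{-4}k$. For $x\in Y$, put $a_x=\kappa-1+\max(u'-\sigma_x,0)$. Suppose that the balls $B(x,a_x)$ are disjoint and avoid the root, and let $\hat x$ be the ancestor of $x$ at distance $a_x$. If
$$Z-u'N+m(2u'+g)\le gk/100,$$
then $Y$ contains at least $k/20$ disjoint triples such that, in each triple, all members satisfy $\sigma_x<u'+g$ and the three vertices $\hat x$ are within distance $g$ of a common vertex.
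\end{claim}

We first deduce the theorem from the claim.

\subsection{Proof of Theorem~\ref{th:spider}}

We start by showing that $Z\ge jk/200$. Otherwise $j\ge1$, and Claim~\ref{cl:triples} applies to the set of all plain vertices with $u'=0$ and $g=j$. For each resulting triple, the three trees $Q_x$ lie in a ball of radius $\kappa-1+j=k-1$. At most $2j$ of the trees $Q_x$ had a deleted limb attached, so for some triple all three are pendant in $T$. This is impossible, since $T$ is $k$-reduced.

Now \eqref{eq:Z} gives $Z\le\kappa u+7600\eps Z$. Therefore
$$u\ge0\qquad\text{and}\qquad Z\le(1+10^{-4})\kappa u.$$

If $u=0$, then $Z=j=0$. The sets $D_x$ are then $k$ paths on $k$ vertices that partition $T$, and their far ends induce a tree $H$. We argue as for the square comb in~\cite{PM}. A ball of radius $k-1$ centred at $v\in H$ misses $d(v,v')$ vertices of the path ending at $v'\in H$. List the vertices of $H-v$ by increasing distance from $v$. The $i$th one is at distance at most $i$, so the radius $i-1$ finishes its path.

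Assume from now on that $u\ge1$. Choose a maximal set of plain vertices whose $q_x$ are at pairwise distance greater than $s$, and call them \emph{guards}. Deleting $Q_x\setminus\{q_x\}$ for all plain $x$ leaves a tree on $O(\sqrt\delta\,k^2)$ vertices, in which the balls of radius $\lfloor s/2\rfloor$ around the guards' $q_x$ are disjoint. So there are $O(\sqrt\delta\,k/\eps)$ guards. Together with the vertices of $X$ that are not plain, they number at most $s-j$. Give each of these vertices $x$ its own radius in $[k-3s,\kappa-2s)$, centred at $c_x$. This ball contains $B(c_x,\rho)$.

Call the other vertices of $X$ \emph{ordinary}. For an ordinary $x$, there is a guard $x'$ with $d(q_x,q_{x'})\le s$. The ball of $x'$ has radius at least $\rho+s$, so it contains $B(q_x,2\rho-L)$, and hence $B(c_x,\rho)\setminus Q_x$. It only remains to cover $Q_x$ for each ordinary $x$. By ($*$), the uncovered part of $Q_x$ lies in a subtree with at most $2(L-\rho)+2\mu\le8s$ vertices, so any radius that is at least $4s$ is enough.

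We will form $2s$ disjoint \emph{teams} of three ordinary vertices, and cover their trees $Q_x$ using only radii in $[0,u+4s)$ and $[\kappa-2s,\kappa)$. This completes the proof: the interval $[u+4s,\kappa-2s)$ contains $N-6s$ radii, one for each vertex of $X$ that is in no team.

Team $i$, for $0\le i<2s$, has a \emph{leader} $x$ and two \emph{followers}. The leader gets the radius $r_i=\kappa-1-i$, centred at distance $r_i$ from $x$ on a path from $x$ through $q_x$. This ball covers $Q_x$, because $x$ is deepest in $Q_x$ and $Q_x\subseteq B(x,\kappa-1)$. Its centre lies in $D_x$, and so outside the trees of the followers.

Call an ordered pair $(x,y)$ of distinct ordinary vertices \emph{close} if $d(x,y)+2\sigma_y\le2(\kappa+u)-1$. Take a maximal family of disjoint close pairs.

\emph{Case 1: the family has at least $5s$ pairs.} Assign each pair $(x,y)$ to a guard $x'$ with $d(q_x,q_{x'})\le s$. There are at most $s$ guards, so we can form $2s$ disjoint groups of two pairs $(x,y)$, $(z,z')$ assigned to the same guard. The $i$th group gives team $i$, with leader $x$ and followers $y,z$. We place the leader's centre $c$ on the path from $x$ to $y$. By ($*$), what remains of $Q_y$ lies in a subtree with at most $d(x,y)-2r_i+2\sigma_y\le2(u+i)+1$ vertices, and we cover it with the radius $u+i$. Also
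$$d(c,z)\le|r_i-L|+2s+L\le r_i+2i+2s.$$
So what remains of $Q_z$ lies in a subtree with at most $2i+4s$ vertices, and we cover it with the radius $u+2s+i$.

\emph{Case 2: the family has fewer than $5s$ pairs.} Let $Y$ be the set of ordinary vertices in none of these pairs, and put $u'=u$ and $g=\lceil u/4\rceil$. Let $x,y\in Y$ be distinct, with $\sigma_y\le\sigma_x$. Since $(x,y)$ is not close, \eqref{eq:thin} gives $d(x,y)>2a_y\ge a_x+a_y$. The balls $B(x,a_x)$ are therefore disjoint. If one of them contains the root, we remove its centre from $Y$. Now $m\le11s+1\le10^{-4}k$, and
$$Z-uN+m(2u+g)\le10^{-4}\kappa u+u^2+3um\le gk/100.$$
We take $2s$ of the triples from Claim~\ref{cl:triples} as teams. The leader $x$ is a member with the largest $\sigma_x$, and its centre is on the path from $x$ to $\hat x$. For a follower $y$ in team $i$ we have $a_x\le a_y$. By ($*$), what remains of $Q_y$ lies in a subtree whose order is at most
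$$a_x+a_y+2g-2r_i+2\sigma_y\le2\max(u,\sigma_y)+2g+2i\le2u+4g-2+2i\le3u+1+2i.$$
Number the followers of team $i$ by $f=2i$ and $f=2i+1$. Follower $f$ gets the radius $u+f$, and also the radius $u-1-f$ if $f<u$. By (F1) and (F2), these radii cover any tree on at most $3u+1+f$ vertices, which is enough.\qed

\begin{proof}[Proof of Claim~\ref{cl:triples}]
For $x\in Y$, let $\Pi_x$ be the path from $x$ to $\hat x$. Let $F$ be the set of vertices that lie on no $\Pi_x$ and are among the $g$ nearest proper ancestors of some $\hat x$. The set $F$ and the sets $\Pi_x\cup Q_x$ are pairwise disjoint, they lie within distance $\kappa-1+u'+g$ of $Y$, and $|\Pi_x\cup Q_x|=\kappa+\max(\sigma_x,u')$. For each $z\in X\setminus Y$, the set $D_z$ has at least $\kappa-u'-g$ vertices farther than this from $Y$. If $z$ is thick, all of $D_z$ qualifies, and if $z$ is thin, then $B(z,\kappa-1-u'-g)$ does, by \eqref{eq:thin}. Counting the vertices of $T'$ gives
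$$|F|+\sum_{x\in Y}\max(\sigma_x-u',0)\le Z-u'N+m(2u'+g)\le gk/100.$$
So at most $k/100$ vertices of $Y$ have $\sigma_x\ge u'+g$. Among the others, take a maximal family of disjoint triples as in the statement. Let $t$ be their number, and let $Y'$ consist of the unused vertices with $\sigma_x<u'+g$. No vertex is within distance $g$ of three vertices $\hat x$ with $x\in Y'$.

At most two $x\in Y'$ have $\hat x$ within distance $g$ of the root. At most $4|F|/g$ have the $\lceil g/2\rceil$ nearest proper ancestors of $\hat x$ in $F$. For any other $x\in Y'$, some ancestor of $\hat x$ at distance $i$, with $1\le i\le\lceil g/2\rceil$, lies on a path $\Pi_y$. Put $\pi(x)=y$. Since $\hat x\notin B(y,a_y)$, this ancestor is at most $i-1$ below $\hat y$. Thus $\hat y$ is a proper ancestor of $\hat x$ at distance at most $2i-1\le g$.

At most $2|Y\setminus Y'|$ of these $x$ have $\pi(x)\notin Y'$. Let $Y''$ be the set of those with $\pi(x)\in Y'$. The map $\pi$ is injective on $Y''$ and sends it into $Y'\setminus Y''$, as otherwise $Y'$ would contain a further triple. Hence
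$$|Y'|\le2|Y'\setminus Y''|\le4+8|F|/g+4|Y\setminus Y'|.$$
It follows that $0.99k\le|Y|\le4+0.08k+5(3t+0.01k)$, and so $t\ge k/20$.
\end{proof}

\section{Stability Result}\label{sec:stab}

As in~\cite{NT}, we pass to \emph{metric trees}, in which each edge is a real interval. The total length of $S$ is $\len S$, and $S/t$ is $S$ with all lengths divided by $t$. A \emph{branch at} a point $o$ is the closure of a component of $S-o$. A \emph{ball of diameter $d$} is a closed ball of radius $d/2$. Its \emph{reach} at $o$ is its radius minus the distance from its centre to $o$.

A \emph{weight} is a positive, nondecreasing, left-continuous function $w$ on $[0,1]$. A \emph{cover} of a set $U$ is a finite family of balls of diameters $d_i\le1$ whose union contains $U$, and its \emph{cost} is $\sum w(d_i)$. Let $c_w(U)$ be the infimum of these costs. A weight is \emph{normalised} if $\int_0^1w=1/2$. It is \emph{admissible} if, for every $a\in[0,1]$, its mean on $[a,1]$ is at most $(1+a)/2$; the mean on $[1,1]$ is $w(1)$. An admissible weight satisfies $w(a)\le(1+a)/2$ for all $a$.

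\subsection{Proof of Theorem~\ref{th:stab}}

The proof rests on four lemmas, of which the last is the main one.

\begin{lemma}\label{lem:contract}
If $\hat T$ is obtained from a tree $T$ by contracting $f$ edges, then $b(T)\le b(\hat T)+2\lceil\sqrt f\rceil$.
\end{lemma}

\begin{lemma}\label{lem:round}
Let $\zeta>0$ and let $D$ be large in terms of $\zeta$. Let $T$ be a tree with at most $D^2$ edges, each of length one. If $c_w(T/D)\le D/4$ for every normalised weight $w$, then $b(T)\le(1+\zeta)D/2$.
\end{lemma}

\begin{lemma}\label{lem:scale}
Let $w$ be a normalised weight and $S$ a metric tree. Then $c_w(S)\le\max(\len S,1)$. If $\len S\ge1$, $0<\eta<1$ and $c_w(S)\ge(1-\eta^2)\len S$, then there are $t\in[1-\eta,1]$ and an admissible weight $w'$ with $c_{w'}(S/t)\ge(1-\eta)\len{S/t}$.
\end{lemma}

\begin{lemma}\label{lem:stab}
Let $0<\beta\le1/1200$, $0<\eps\le\beta^2/100$ and $\eta=\beta^3\eps^2$. Let $S$ be a metric tree with $\len S\ge\beta^{-2}$ and with at most $\beta^3\len S$ edges shorter than $\eps$. If $c_w(S)\ge(1-\eta)\len S$ for some admissible $w$, then either
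\begin{enumerate}[(a)]
\item at most $\beta^2\len S$ paths cover all of $S$ except for a part of length $O(\beta)\len S$, or
\item $S$ has at least $(2-O(\beta))\len S$ points at pairwise distance at least $1-40\beta$.
\end{enumerate}
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{th:stab}]
Let $\beta$ be small in terms of $\delta$. Put $\eps_0=\beta^2/100$ and $\eps_{i+1}=(\beta^3\eps_i^2)^4/400$. Choose $\xi$ with $\xi\le\sqrt{\eps_{i+1}}/4$ for all $i\le60\beta^{-3}$.

The vertices of degree other than two divide $T$ into fewer than $6k$ paths, called \emph{segments}. For some $i\le60\beta^{-3}$, at most $\beta^3k/10$ segments have length in $[3\eps_{i+1}k,3\eps_ik)$. Put $\eps=\eps_i$, $\tau=\eps_{i+1}$ and $\eta=\beta^3\eps^2$, so that $20\sqrt\tau=\eta^2$. Contract all segments shorter than $3\tau k$, and call the resulting tree $\hat T$. At most $18\tau k^2$ edges are contracted, so Lemma~\ref{lem:contract} gives $b(\hat T)>(1-9\sqrt\tau)k$.

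Let $D=2(1-10\sqrt\tau)k$ and $S=\hat T/D$. By Lemma~\ref{lem:round} with $\zeta=\sqrt\tau$, some normalised weight $w$ satisfies
$$c_w(S)>D/4\ge(1-\eta^2)k^2/D\ge(1-\eta^2)\len S.$$
Lemma~\ref{lem:scale} shows that $\len S>D/4$, and it provides $t$ and $w'$. Regard each surviving segment as a single edge of $S/t$. At most $\beta^3k/10\le\beta^3\len{S/t}$ of these edges are shorter than $\eps$, so Lemma~\ref{lem:stab} applies to $S/t$ and $w'$.

We have $tD=(2-O(\beta))k$ and $\len{S/t}=(1/2+O(\beta))k$. Undoing the contraction turns paths into paths, does not decrease distances, and adds $O(\beta k^2)$ vertices. So outcome (a) makes $T$ $\delta$-path-like. Outcome (b) makes it $\delta$-spider-like, once each point is moved to a nearest vertex.
\end{proof}

\subsection{Covers of metric trees}

We first show that $c_w(S)\le\len S$ when $w$ is admissible and $\len S\ge1$. This is essentially a dual form of the theorem of Wu and Lu~\cite{WL}, which was conjectured in~\cite{NT}. We give a direct proof, since we need further properties of the covers. The sliding pair of balls and the stretching of uniform distributions used below come from Norin and Turcotte~\cite{NT}.

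\begin{lemma}\label{lem:gap}
Let $O\subseteq(0,1)$ be a finite union of open intervals, of measure $2\sigma$. For $x\in[0,1]$, let $x^+$ be the least point of $[x,1]\setminus O$. If $w$ is admissible and $X$ is uniform on $[a,1]$, then $\mathbb E\,w(X^+)\le\mathbb EX+\sigma$.
\end{lemma}

\begin{proof}
Write $f[a,a']$ for the mean of $f$ on $[a,a']$. Suppose that $f$ is nondecreasing and that $f[a,1]\le(1+a)/2+c$ for all $a$. Let $f^+$ equal $f(t)$ on an interval $(s,t)$, and equal $f$ elsewhere. We show that $f^+$ satisfies the same inequalities with $c+(t-s)/2$ in place of $c$. The lemma follows by applying this to each component of $O$ in turn.

There is nothing to prove for $a\ge t$. For $s\le a<t$, we have $f^+[a,1]\le f[t,1]$, which suffices. For $a<s$, put $p=(s-a)/(1-a)$ and $q=(s-a)/(t-a)$. By monotonicity,
$$f^+[a,1]\le p\,f[a,t]+(1-p)f[t,1]=q\,f[a,1]+(1-q)f[t,1]\le\frac{1+a}2+c+\frac{t-s}2.\qedhere$$
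\end{proof}

\begin{lemma}\label{lem:star}
Let $w$ be admissible. Let $S$ be the union of $p\ge2$ subtrees $S_1,\dots,S_p$ of diameter at most $1$, any two of which meet exactly in a point $o$. Let $H_i$ be the depth of $S_i$ from $o$, and suppose that $H_1\le\dots\le H_p$ and $H_1+H_2>1$. Then $S$ has a random cover by $p$ balls, of expected cost at most $\len S$, with the following properties.
\begin{enumerate}[(i)]
\item For every $t>0$, each ball has diameter less than $t$ with probability at most $t$.
\item If $H_1$ or $H_2$ lies in $[\eps,1-\eps]$, then with probability at least $\eps/2$ some ball has reach at least $\eps/2$ at $o$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $z_i$ be a deepest point of $S_i$. Consider a component of $S_i\setminus[o,z_i]$ that is attached at distance $s$ from $z_i$ and has depth $h$. We associate with it the interval $(s-h,s+h)\subseteq(0,1)$. The union $O_i$ of these intervals has measure at most $2(\len{S_i}-H_i)$. If $d\notin O_i$, then each component has $s+h\le d$ or $s-h\ge d$. Therefore
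\begin{equation}\label{eq:split}
\text{every point of $S_i$ is within $d$ of $z_i$ or within $H_i-d$ of $o$.}
\end{equation}

Let $V$ be uniform on $[0,1]$. Independently, choose $I\in\{1,2\}$ with probabilities proportional to $1-H_1$ and $1-H_2$, or arbitrarily if both vanish. Put
$$X_I=H_I+(1-H_I)V,\qquad X_{3-I}=H_1+H_2-X_I,\qquad X_i=1-2(1-H_i)V\quad(i\ge3).$$
Both $X_1$ and $X_2$ are uniform on $[H_1+H_2-1,1]$, and $X_i$ is uniform on $[2H_i-1,1]$ for $i\ge3$. Hence $\sum\mathbb EX_i=\sum H_i$. Let $d_i=X_i^+$, taken with respect to $O_i$. By Lemma~\ref{lem:gap}, the expectation of $\sum w(d_i)$ is at most $\len S$, and (i) is clear.

The ball $B_i$ has diameter $d_i$ and is centred at distance $d_i/2$ from $z_i$. The centre is on $[z_1,z_2]$ if $i\le2$, and on $[z_i,o]$ otherwise. Since $[z_1,z_2]$ is a longest path of $S_1\cup S_2$, for $i\le2$ the ball $B_i$ contains all points of $S_1\cup S_2$ within $d_i$ of $z_i$. As $d_1+d_2\ge H_1+H_2$, it follows from \eqref{eq:split} that $B_1$ and $B_2$ cover $S_1\cup S_2$.

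For $i\le2$, the reach of $B_i$ at $o$ is $\min(H_i,d_i-H_i)$. This gives (ii), because $X_i\ge1-\eps/2$ with probability at least $\eps/2$. It also shows that, for each $i\ge3$, the reach of $B_I$ at $o$ is at least $(1-H_i)V\ge H_i-X_i$. The ball $B_i$ contains all points of $S_i$ within $d_i$ of $z_i$, so $B_i$ and $B_I$ cover $S_i$ by \eqref{eq:split}.
\end{proof}

\begin{lemma}\label{lem:basic}
Let $w$ be admissible and $\len S\ge1$. Then $S$ has a random cover by at most $2\len S$ balls that satisfies (i) and has expected cost at most $\len S$. In particular, $c_w(S)\le\len S$.
\end{lemma}

\begin{proof}
We may assume that $S$ cannot be split at a point into two subtrees of length at least $1$. If $\diam(S)\le1$, use one ball of diameter $1$. Otherwise, let $o$ be a point at which every branch has length at most $\len S/2$. Each branch at $o$ is shorter than $1$, or $S$ could be split. Group these branches into as few subtrees of diameter at most $1$ as possible. There are $p\ge2$ groups, and the depths of any two add up to more than $1$, as otherwise they could be merged. So $p\le2\len S$, and Lemma~\ref{lem:star} applies.
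\end{proof}

\subsection{Proof of Lemma~\ref{lem:stab}}

The first claim shows that branching far from the ends of a tree saves a definite amount. The second deals with the ends.

\begin{claim}\label{cl:gain}
Let $Q$ be a metric tree with edge lengths in $[\eps,1/2]$, and suppose that $3\le\len Q\le3/(100\eps)$ and $c_w(Q)>\len Q-\eps^2/4$. Then $Q$ has a path $K$, possibly trivial, and a subtree $K^+\supseteq K$, with $K^+=K$ or $\len{K^+}\le2$, such that the rest of $Q$ consists of branches at the ends of $K$. Each of these branches is shorter than $1$ once its first edge is removed.
\end{claim}

\begin{proof}
Let $K$ be the union of the edges whose removal leaves two components of length at least $1$. If there is no such edge, orient every edge towards its longer side and let $K=K^+$ be a sink. Otherwise $K$ is a subtree.

Suppose that a vertex $v$ is incident with two edges of $K$. Let $A_1,A_2$ be the corresponding branches at $v$, and let $S_v$ be the union of $v$ and the other branches. We claim that $\len{S_v}<1-\eps$. If not, attach a new edge of length $\eps$ to $S_v$ at $v$, and apply Lemma~\ref{lem:basic} to the resulting tree. With probability at least $1-4\eps\len Q\ge3/4$, all balls have diameter at least $2\eps$. In that event, the ball containing the new leaf has reach at least $\eps$ at $v$, once any centre on the new edge is moved to $v$. It then covers an initial length $\eps$ of both $A_1$ and $A_2$. We cover what is left of $A_1$ and $A_2$ by Lemma~\ref{lem:basic}. The expected total cost is at most $\len Q+\eps-\frac34\cdot2\eps$, a contradiction.

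In particular, no vertex is incident with three edges of $K$, so $K$ is a path. Let $K^+$ be the union of $K$ and the trees $S_v$ at its interior vertices. The branches at the ends of $K$ have the required property, by the definition of $K$.

Suppose that $\len{K^+}>2$ and that some $S_v$ is nontrivial. For a point $y$ of $K$ other than an end, let $M(y)$ be the union of $[v,y]$ and the trees $S_x$ with $x\in[v,y]$. Moving from $v$ in one of the two directions, we meet a first such point $y$ with $\len{M(y)}\ge1$. We have $d(v,y)\ge\eps$, since $\len{S_v}<1-\eps$. The rest of $Q$ consists of a branch at $v$ of length at least $1+\eps$, and a branch at $y$ of length at least $1$. The latter has length at least $1+\eps$ if $y$ is a vertex.

If $\diam(M(y))\le1$, cover $M(y)$ with one ball of diameter $1$, at cost at most $\len{M(y)}$. Since $M(y)$ extends at least $\eps$ from $v$ in two directions, this ball has reach at least $\eps$ at $v$. We save $\eps$ on the remaining branch at $v$, so $c_w(Q)\le\len Q-\eps$.

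Otherwise $\len{M(y)}>1$, so $y$ is a vertex and $S_y$ is nontrivial. By the choice of $y$, the part of $M(y)$ outside $S_y$ has length at most $1$. Lemma~\ref{lem:star} applies to this part and $S_y$, whose depth is in $[\eps,1-\eps]$. By (ii), with probability at least $\eps/2$ we save $\eps/2$ on the remaining branch at $y$. So $c_w(Q)\le\len Q-\eps^2/4$. Both cases contradict the hypothesis.
\end{proof}

For a branch $A$ at an end $a$ of $K$ as in Claim~\ref{cl:gain}, let $U_A$ be the set of its points at distance more than $1/2$ from $a$. Then $\len A<3/2$ and $\diam(U_A)<1$. Call $A$ \emph{tight} if $U_A\ne\varnothing$ and $c_w(U_A)>\len A-\beta$.

\begin{claim}\label{cl:leg}
We always have $c_w(U_A)\le\len A$. If $A$ is tight, then $w(3/4)\le3/5$. Moreover, for some $i\in\{1,2\}$, we then have $\len A\le i(1/2+21\beta)$, and $A$ contains $i$ points at distance at least $1/2$ from $a$ and at least $1-40\beta$ from each other.
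\end{claim}

\begin{proof}
Assume that $U_A\ne\varnothing$. Let $y,z$ be points of its closure at distance $\Delta=\diam(U_A)$, and let $Y$ be the subtree spanned by $a,y,z$. Then
$$g:=\len A-\frac{1+\Delta}2=(\len A-\len Y)+\frac{d(a,y)-1/2}2+\frac{d(a,z)-1/2}2\ge0,$$
and $c_w(U_A)\le w(\Delta)\le\len A-g$.

Suppose that $A$ is tight, so that $g<\beta$. A point of $U_A$ is within $\len A-\len Y$ of a point on $[a,y]$ or $[a,z]$. By the displayed identity, it is within $2g$ of $y$ or $z$. Hence two balls of diameter $4\beta$ cover $U_A$. Both $w(\Delta)$ and $2w(4\beta)$ therefore exceed $(1+\Delta)/2-\beta$, and
$$\frac12\ge\int_0^1w\ge(\Delta-4\beta)w(4\beta)+(1-\Delta)w(\Delta)\ge\frac12+\frac{\Delta(1-\Delta)}4-5\beta.$$
So $\Delta\le40\beta$ or $\Delta\ge1-40\beta$. These give the last assertion with $i=1$ and $i=2$, respectively. In both cases $w(40\beta)\ge1/2-11\beta$. Then $1/2\ge(3/4-40\beta)(1/2-11\beta)+w(3/4)/4$, which yields $w(3/4)\le1/2+113\beta\le3/5$.
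\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:stab}]
Subdivide the edges longer than $1/2$ into edges with lengths in $[1/4,1/2]$. Apply (F3) with $C=\beta^{-2}$ to obtain $q\le\beta^2\len S$ pieces. The numbers $\len Q-c_w(Q)$ are nonnegative by Lemma~\ref{lem:basic}, and their sum is at most $\eta\len S$. So the pieces to which Claim~\ref{cl:gain} does not apply have total length at most $3C(\beta^3+4\eta/\eps^2)\len S=15\beta\len S$.

For any other piece $Q$, put a ball of diameter $1$ at each end of $K$, and cover $K^+$ and the sets $U_A$ separately. Since $c_w(K^+)\le c_w(K)+2$, we obtain
$$\len Q-c_w(Q)\ge\bigl(\len K-c_w(K)\bigr)+\sum_A\bigl(\len A-c_w(U_A)\bigr)-4.$$
The first term is at least $-1$. Each term of the sum is nonnegative, and it is at least $\beta\len A/2$ if $A$ is not tight. Summing over these pieces, and using $\eta\len S+5q\le6\beta^2\len S$, we see that the branches that are not tight have total length at most $12\beta\len S$. If no branch is tight, then the paths $K$ give (a).

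If some branch is tight, then balls of diameter $3/4$ show that $c_w(K)\le\frac45\len K+1$ for every $K$. The same sum then shows that the paths $K$ have total length at most $30\beta^2\len S$. So the tight branches have total length $(1-O(\beta))\len S$. Discard the at most $2q$ of them that contain a shared vertex other than their root. The others are branches of $S$ with disjoint interiors. Points given by Claim~\ref{cl:leg} in two different branches are therefore at distance at least $1$, and we obtain (b).
\end{proof}

\subsection{Proofs of Lemmas~\ref{lem:contract}, \ref{lem:round} and~\ref{lem:scale}}

\begin{proof}[Proof of Lemma~\ref{lem:contract}]
Assume $f\ge1$ and let $g=\lceil\sqrt f\rceil$. Root $T$. Repeatedly mark a lowest vertex that has at least $g$ contracted edges below it, and delete its proper descendants. At most $g$ vertices are marked, and a path of $T$ with no marked interior vertex has at most $g$ contracted edges.

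Take an optimal cover of $\hat T$, lift its centres to $T$, and increase its radii by $g$. Add a ball at each marked vertex, using the next $g$ radii. Consider a vertex of $T$ and the path to it from the centre that covered it in $\hat T$. The vertex is covered from the last marked interior vertex of this path, or from that centre if there is none.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:round}]
Choose an integer $m$ large in terms of $\zeta$, and an integer $C$ large in terms of $m$. By (F3), split $T/D$ into $q\le1+D/C$ pieces of length at most $3C$. We use only the diameters $i/m$ with $1\le i\le m$. A cover then has a \emph{type} in $\mathbb N^m$, which counts its balls of each diameter. Let $V_Q$ be the finite set of minimal types of covers of the piece $Q$. Put $M=D/(2m)+2q$.

We claim that there are points $v_Q$ in the convex hulls of the $V_Q$ such that every coordinate of $\sum v_Q$ is at most $M$. Otherwise, by separation, some vector $\lambda$ with positive entries satisfies
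$$\sum_Q\min_{v\in V_Q}\lambda\cdot v>M\sum_i\lambda_i.$$
Since balls can be enlarged, this remains true when each $\lambda_i$ is replaced by $\min_{i'\ge i}\lambda_{i'}$. So we may take $\lambda$ nondecreasing, with $\sum\lambda_i=m/2$. Define $w(x)=\lambda_{\lceil mx\rceil}$ and $w(0)=\lambda_1$. This is a normalised weight, and the left-hand side above is $\sum c_w(Q)$. A cover of $T/D$ gives covers of the pieces if we assign each ball to a piece containing its centre, and give each piece a ball of diameter $1$ at each of its shared vertices. Hence $\sum c_w(Q)\le D/4+2q\lambda_m\le Mm/2$, a contradiction.

We now round as in the Shapley--Folkman lemma. The coefficients of the convex combinations satisfy $q$ equations and $m$ inequalities, besides nonnegativity. An extreme solution has at most $q+m$ nonzero coefficients, so $v_Q\in V_Q$ for all but at most $m$ pieces. By Lemma~\ref{lem:basic}, each exceptional piece can be covered by $6C$ balls of diameter $1$. Thus $T/D$ has a cover with at most $M'=\lceil M\rceil+6Cm$ balls of each diameter.

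Move the centres to nearest vertices, and replace the balls of diameter $i/m$ by balls of $T$ with distinct radii in $(iM',(i+1)M']$. These are large enough, since $M'\ge D/(2m)$. Therefore $b(T)\le(m+1)M'+1\le(1+\zeta)D/2$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:scale}]
We may assume that $\len S\ge1$, by extending $S$ if necessary. Let $W(x)=\int_0^xw$. Suppose that $\lambda>0$ and that $t>0$ minimises $W(x)-\lambda x^2/2$ on $[0,1]$. Then $w'(x)=w(tx)/(\lambda t)$ satisfies $\int_a^1w'\le(1-a^2)/2$ for all $a$. By left-continuity $w'(1)\le1$, so $w'$ is admissible. Rescaling covers gives
\begin{equation}\label{eq:scale}
c_w(S)\le\lambda t\,c_{w'}(S/t).
\end{equation}

First take $\lambda=\lambda_0:=\min_{0<x\le1}2W(x)/x^2$. This minimum is attained because $w(0)>0$, and it is at most $1$. By \eqref{eq:scale} and Lemma~\ref{lem:basic}, $c_w(S)\le\lambda_0\len S\le\len S$. Under the second hypothesis, we also get $\lambda_0\ge1-\eta^2$.

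Now take $\lambda=1+\eta$ and a corresponding minimiser $t$. Then
$$-(\eta+\eta^2)t^2\le2W(t)-\lambda t^2\le2W(1)-\lambda=-\eta,$$
so $t\ge1-\eta$. Finally, \eqref{eq:scale} gives $c_{w'}(S/t)\ge(1-\eta)\len{S/t}$.
\end{proof}

\section{Conclusion and Further Directions}

We have shown that the BNC has at most finitely many counterexamples. A value of $n_0$ could be extracted from the proof, but it would be far too large for a computer search. For graphs of moderate order, the bound of Bastide et al.~\cite{Bastide} remains the best general one that we know.

The size of $n_0$ comes mostly from Theorem~\ref{th:stab}, where the saving in Claim~\ref{cl:gain} depends on the length of the shortest edge and forces a separation of scales. A version of that claim which tolerates short edges would lower $n_0$ considerably.

It would also be interesting to describe the trees on $k^2$ vertices with burning number exactly $k$. For large $k$, those with at most $3k$ leaves are path-like or spider-like, but we do not know their exact structure.

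\end{document}
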